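\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hi}{h^{\infty}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Arnold diffusion in a full ball of potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold diffusion is known to be typical near a convex integrable Hamiltonian in the cusp-residual sense, in which the admissible size of a perturbation depends on its direction. We show that the cusp disappears after one arbitrarily $C^r$-small symplectic change of the integrable system. For the resulting integrable Hamiltonian $H_0$, with any number $n\ge3$ of degrees of freedom, an open and dense subset of a whole ball of smooth potentials $Q$ gives $H_0+Q$ an almost dense orbit on every energy level of a prescribed range.
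\end{abstract}
\maketitle

\section{Introduction}

A small perturbation of a convex integrable Hamiltonian keeps most of its invariant tori. With three or more degrees of freedom these tori do not divide the energy levels. Arnold \cite{Ar1} gave an example in which an orbit slips between them and changes its actions by an amount independent of the size of the perturbation. He expected the example to describe the general case.

\smallskip
\noindent{\bf Conjecture} (\cite{Ar2}). {\it For a typical small perturbation, given neighborhoods of two unperturbed tori of equal energy are joined by an orbit.}
\smallskip

For convex systems with three degrees of freedom a solution was announced by Mather \cite{Ma2}. Proofs were given by Cheng \cite{C1,C2} and by Kaloshin and Zhang \cite{KZ}; see also \cite{Mar}. In higher dimensions, diffusion along one resonance was obtained in \cite{BKZ}, and Cheng and Xue \cite{CX} found orbits that visit prescribed balls. A recent preprint of Gulkanov \cite{Gu} treats generic analytic systems without convexity.

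In all these results the perturbation is $\eps P$, where the direction $P$ is typical and $\eps<\eps_P$. No lower bound for $\eps_P$ is available. Thus the perturbations fill a cusp, and they are not known to be dense in any ball. One would like diffusion to be open and dense in a whole ball. The difficulty is that a ball contains perturbations whose resonant terms vanish, or degenerate, to any accuracy.

\subsection{Statement of the main result}
Let $n\ge3$ and $3\le r<\infty$. Let $h\in C^r(\R^n)$ have positive definite Hessian and superlinear growth, and let $J\subset(\min h,\infty)$ be a compact interval. A Hamiltonian $H$ on $\T^n\times\R^n$ is {\it $\delta$-diffusive} if, for every $E\in J$, some orbit in $H^{-1}(E)$ passes at distance less than $\delta$ from each point of $H^{-1}(E)$.

\begin{theo}\label{main}
There are an integer $s_0=s_0(n,r)$ and symplectic diffeomorphisms $\Psi$ of $\T^n\times\R^n$, as $C^r$-close to the identity on a given bounded set as we wish, for which the integrable Hamiltonian $H_0=h\circ\Psi^{-1}$ has the following property. For each $\delta>0$ there is $\eps_0>0$ such that, for all $s_0\le s\le\infty$, the potentials $Q$ for which $H_0+Q$ is $\delta$-diffusive form an open and dense subset of the ball
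$$
\{Q\in C^s(\T^n):\|Q\|_{C^{s_0}}<\eps_0\}.
$$
\end{theo}

By Poincar\'e recurrence, such a system has orbits that visit any finitely many $\delta$-balls centered on the level, in any order. This is the conclusion of \cite[Theorem 1.1]{C1} and of \cite{CX}. What is new is the set of perturbations: the cusp-residual set is replaced by an open and dense subset of a standard ball. The map $\Psi$ is chosen once, before $\delta$ and $Q$, and almost every map of an explicit random model will do. When $r$ is large, KAM theory applies to all these systems.

The theorem falls short of the statement with $\Psi=\mathrm{id}$, which we do not prove. It is essential for our argument that $H_0$ is less smooth than the potentials. Balls of perturbations that depend on the momentum are not treated.

\subsection{Brief review of weak KAM theory}
Let $M=\R^n/\mathbb L$ be a finite cover of $\T^n$ and let $L$ be a Tonelli Lagrangian on $M$. Its critical value $E$ is the least number for which the action $A(\gamma)=\int(L+E)\,dt$ is non-negative on closed curves. We use the following facts \cite{Fa,Be1,Be2,CP}.

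(W1) A {\it subsolution} is a function $u$ whose increment along any curve is at most the action. The difference is the {\it defect}, and curves of zero defect are {\it calibrated}. Calibrated curves are orbits of energy $E$, so they have no corners. A {\it $u$-line} is a curve defined on $\R$ and calibrated by $u$. A {\it line} is a $u$-line for some $u$; equivalently, each of its arcs minimizes $A$ between its ends.

(W2) The barrier $\hi(x,y)$ is the lower limit of the least action from $x$ to $y$ as the duration tends to infinity. The Aubry set $\A=\{\hi(x,x)=0\}$ is divided into static classes by the relation $\hi(x,y)+\hi(y,x)=0$. Each class is a compact union of lines calibrated by all subsolutions, and the difference of two subsolutions is constant on it. Each end of a line is asymptotic to one class. Some $C^1$ subsolution is strict outside $\A$. There is a $C^{1,1}$ subsolution, with bounds that are uniform over $C^2$-bounded, uniformly convex families.

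(W3) {\it Backward solutions} are the functions $u=\inf_z[t_z+\hi(z,\cdot)]$. One may take $z\in\A$ and $t_z=u(z)$. Every point is the end of a half-line calibrated by $u$. {\it Forward solutions} are the functions $v=\inf_z[\hi(\cdot,z)+t_z]$, with the symmetric properties; $-v$ is a subsolution. Both kinds are equi-Lipschitz and stable under limits. The minimum set of $u+v$ is a union of lines calibrated by $u$ and by $-v$.

(W4) For a backward solution $u$, order the classes by $a\preceq b$ if $u(b)=u(a)+\hi(a,b)$. A $u$-line from $a$ to $b$ has $a\preceq b$, and lies in $\A$ if $a=b$. If $a\ne b$ it is calibrated by $\hi(a,\cdot)$ and is called a {\it connection}. If $u$-lines from $a$ to $b$ accumulate on a $u$-line from $a'$ to $b'$, then $a\preceq a'$ and $b'\preceq b$. When there are finitely many classes, $a\preceq b$ implies that a chain of $u$-lines leads from $a$ to $b$.

(W5) The Aubry set is upper semi-continuous at every Lagrangian with finitely many static classes \cite{Be3}.

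We identify $c\in\R^n$ with the form $c\cdot dx$. The critical value $\alpha(c)$ of $L-c$ is convex in $c$ and is unchanged by finite covers.

\subsection{Outline of the proof}
In Section 2 we choose $\Psi$ at random. A ball of very smooth functions has small entropy. Hence one $\Psi$ makes the averaged potentials of {\it all} perturbations in the ball non-degenerate, in a weak but quantitative sense. We also prove a generic finiteness theorem for connections. Finiteness of the static classes goes back to Bernard and Contreras \cite{BC}, and the use of a finite-dimensional family of barriers to Cheng and Yan \cite{CY}. Both arguments use the isolation principle of \cite{MVV}.

Section 3 constructs orbits. It is an autonomous version of Bernard's forcing relation \cite{Be2}, and it includes the cohomology equivalence of \cite{Ma1,LC}.

Our non-degeneracy does not give invariant cylinders. It does not even keep the channel of a resonance open; it only shows that minimal orbits miss a tube of codimension two. In Section 4 we put a weak magnetic field in that tube. This opens the channel and leaves the equations of the relevant orbits unchanged.

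In Section 5 we cross each double resonance, either through its flat, as proposed by Mather, or around it, as in \cite{C1}. Section 6 completes the proof.

\section{Random coordinates}

\subsection{The transformation}
All coefficients $\xi$ below are independent and uniform in $[-1,1]$. Fix a smooth $\phi:\R^n\to[0,1]$, equal to $1$ on $[-1,1]^n$ and supported in $(-2,2)^n$. The {\it bumps} of size $\ell=2^{-j}$, $j\ge3$, are the functions $\phi((\cdot-z)/\ell)$ on $\T^n$ with $z\in\ell\Z^n/\Z^n$. A {\it random function of order $s$} is a sum
$$
\varrho\sum_{\ell,z}\ell^{s+1}\xi_{\ell,z}\,\phi((\cdot-z)/\ell)
$$
with small $\varrho>0$. Its $C^s$ norm is $O(\varrho)$.

Let the components of $\psi-\mathrm{id}$ be random functions of order $r+1$. Let $B$ be an open ball containing $\{h\le\max J+1\}$. Take a sequence $G_j\in C_c^\infty(\T^n\times B)$ that contains a $C^1$-dense subset of $C^\infty_c(O)$ for each open $O\subset\T^n\times B$. Put $S=\sum\varrho_j\xi_jG_j$, with small $\varrho_j>0$ decreasing fast. The relations
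$$
x=X+\partial_yS(X,y),\qquad Y=y+\partial_XS(X,y)
$$
define a symplectic map $(x,y)\mapsto(X,Y)$. Let $\Psi$ be this map followed by the cotangent lift of $\psi$. Then $\Psi$ conjugates $H_0+Q$ to
\begin{equation}\label{H}
H(x,y)=h(y)+Q(\Xi(x,y)),\qquad \Xi(x,y)=\psi(X(x,y)).
\end{equation}
We work with $H$, which is Tonelli for small $Q$, and with its Lagrangian $L$.

The following principle is proved by conditioning successively.

\smallskip
\noindent(I) {\it Suppose that, for $1\le i\le m$, the function $F_i$ does not depend on $\xi_{i+1},\dots,\xi_m$ and is monotone in $\xi_i$ with slope at least $\kappa$ in absolute value. Then the probability that all $F_i$ lie within $\rho$ of a given number is at most $(\rho/\kappa)^m$.}

\subsection{Finiteness of classes and of connections}
Let $\zeta$ be a one-form on a finite cover $M$. A connection of $L-c-\zeta$ is {\it free} if it is an orbit of $L$ with energy in $J$, and its projection to $\T^n$ is not the projection of an orbit of the Aubry set. If $\zeta=0$ and $\alpha(c)\in J$, every connection is free.

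\begin{theo}\label{finite}
Let $Q=Q_0+V$, where $Q_0$ is a $C^2$-small Morse function and $V$ is a sufficiently small random function of order $s\ge3$. Let $\mathcal Z$ be a finite-dimensional space of smooth one-forms on $M$. Almost surely, for all $c\in B$ and all $\zeta\in\mathcal Z$ with $\|\zeta\|_{C^2}\le1$, the Lagrangian $L-c-\zeta$ has finitely many static classes and finitely many free connections.
\end{theo}

\begin{proof}
Write $L_\sigma=L-c-\zeta$, where $\sigma$ ranges over a bounded subset of $\R^p$. Calibrated curves have uniformly bounded speed, and we consider only curves with this bound. So the critical value $E_\sigma$ and the action per unit time are Lipschitz in $\sigma$. The {\it trace} of $\gamma$ is the curve $\Xi(\gamma,\partial_vL(\gamma,\dot\gamma))$ in $M$. The derivative of $L$ in a coefficient of $V$ is $-\varrho\ell^{s+1}$ times the bump, evaluated on the trace. Changing that coefficient moves the trace by $O(\ell^s)$.

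{\it Step 1.} Let $D$ be the degree of the cover. Put $m=p+2$, $K=m(2n+s+1)+1$ and $T=\ell^{-K}$. We claim that almost surely, for all small dyadic $\ell$, the following does not occur: there are $2Dm$ curves of duration $T$, each calibrated for a parameter within $1/T$ of a common $\sigma$, whose traces are pairwise more than $10n\ell$ apart.

Suppose it does occur. Each trace spends time at least $\ell^nT$ over the central cube of a bump of size $\ell$. At most $D$ of the traces come within $\ell$ of the support of that bump. By Tur\'an's theorem we can select $m$ curves $\gamma_i$, each of whose traces stays away from the bumps of the others.

Let $F_i$ be the infimum of $\int L_\sigma$ over the curves of duration $T$ that have these two properties of $\gamma_i$. Here traces are computed with the $m$ coefficients set to zero, and the cube is slightly enlarged. Of those coefficients, $F_i$ depends only on the $i$-th, with slope at least $\varrho\ell^{s+1+n}T$ in absolute value. Moreover $|F_i+E_\sigma T|\le C$. Round $\sigma$ to accuracy $1/T$ and $E_\sigma T$ to an integer. By (I) the total probability is at most
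$$
CT^{p+1}\ell^{-nm}(\ell^{s+1+n}T)^{-m}=C\ell .
$$
The Borel--Cantelli lemma proves the claim. By (W2), Aubry orbits lie on a uniformly Lipschitz graph. The map $\Xi$ is bi-Lipschitz on that graph, since it is $C^1$-close to the projection. Distinct classes therefore have separated traces, and there are finitely many classes.

{\it Step 2.} We show that a bounded set of backward solutions, for varying $\sigma$, has finite upper box dimension in $C^0$. The bound on the dimension will not depend on the random coefficients.

Take $T'=C\ell^{-n}T$ so large that each curve of duration $T'$ contains an arc of duration at least $T$ with $\ell$-close ends. Divide the parameters into $O((T'/\ell)^p)$ pieces of diameter $\ell/T'$, and fix one piece. A {\it loop} is an arc with $\ell$-close ends and duration in $[T,T']$, calibrated for a parameter of the piece. A loop has defect $O(\ell)$ for every subsolution of every parameter of the piece. Its momentum is therefore within $O(\ell^{1/3})$ of the differential of a fixed $C^{1,1}$ subsolution.

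Take a maximal family of loops whose traces are $10n\ell$ apart. It has fewer than $2Dm$ members. By the bi-Lipschitz property, every loop passes within $O(\ell^{1/3})$ of one of them. Suppose two backward solutions $u,u'$ of the piece agree up to $\ell$ at the initial points of these loops. Then they agree up to $O(\ell)$ along them. The $u$-calibrated curve of duration $T'$ ending at any point $x$ contains a loop. Hence $u'(x)\le u(x)+O(\ell^{1/3})$, and conversely. This gives a cover by $\ell^{-O(1)}$ balls of radius $O(\ell^{1/3})$. Forward solutions are treated in the same way.

{\it Step 3.} Suppose that $L_\sigma$ has infinitely many free connections from a class $a$ to a class $b$. For a large $m$, choose $\gamma_1,\dots,\gamma_m$ among them with distinct projections to $T\T^n$. Along each one $\dot X\ne0$, so it has a point where $dQ(\Xi)\neq0$. Near that point, the derivative of $H$ in the coefficient of $G_j$ is the derivative of $G_j(X,y)$ in a non-zero $y$-direction. This direction is transversal to the orbit. Thus some coefficient $\xi_i$ of $S$ changes the action of $\gamma_i$ to first order, and changes $L$ only near that point. We may assume that it does not change $L$ near the other $\gamma_j$ or near the Aubry orbits.

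Let $\xi^0$ be close to $\xi=(\xi_1,\dots,\xi_m)$, and let $w$ be a strict subsolution. The function $L_\sigma+E_\sigma-dw$ vanishes only on the Aubry orbits. Replacing $\xi$ by $\xi^0$ changes it by a factor between $1/2$ and $2$, so the critical value and the classes are unchanged. For both values, half-lines calibrated by $\hi(a,\cdot)$ that end near $a$ stay near the orbits of $a$. Hence the barriers $f^-=\hi(a,\cdot)$ and $f^+=\hi(\cdot,b)$, computed for $\xi^0$, agree with those for $\xi$ near $a$ and near $b$ respectively.

For a large integer $T$, let $F_i$ be the infimum of
$$
f^-(\gamma(-T))+\int_{-T}^TL_\sigma\,dt+f^+(\gamma(T))
$$
over a small $C^1$-ball that contains $\gamma_i|_{[-T,T]}$. Then $F_i=\hi(a,b)-2TE_\sigma$ for all $i$. In a small box around $\xi$, the function $F_i$ depends only on $\xi_i$, with slope bounded away from zero. The coefficients, balls and boxes can be taken from countable lists.

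Freeze all other coefficients. By Fubini's theorem we may assume that Step 2 holds for a countable dense set of $\xi^0$. Fix one of them. The data $\sigma$, $f^\pm$ and the common value of the $F_i$ can be rounded to accuracy $\rho$ in $O(\rho^{-m_0})$ ways, with $m_0$ independent of $m$. By (I) the probability is $O(\rho^{m-m_0})$ for all $\rho>0$. It vanishes if $m>m_0$. The events used here are projections of Borel sets, so they are measurable.
\end{proof}

Only countably many pairs $(M,\mathcal Z)$ will be needed: $\mathcal Z=0$ on every finite cover, and the spaces of Section 4. We call $H$ {\it regular} if the conclusion holds for all of them.

\subsection{The averaged potentials}
Let $N$ and $R$ be large integers, and let $P$ be any function on $\T^n$ with
\begin{equation}\label{P}
\|P\|_{C^N}\le R,\qquad \max P=0,\qquad \min P=-1 .
\end{equation}
Let $\pi:\T^n\to\T^d$, $d=1$ or $2$, be given by a basis of a primitive sublattice $\Lambda\subset\Z^n$. For $y\in B$, let $U(\theta)$ be the mean of $P(\Xi(\cdot,y))$ on $\pi^{-1}(\theta)$. For a positive definite matrix $\mathsf A$ and a number $e$, the Jacobi length is
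$$
\cL_e(\gamma)=\int\sqrt{2(e-U(\gamma))_+\langle \mathsf A^{-1}\dot\gamma,\dot\gamma\rangle}\,dt .
$$
We assume that $\|\pi\|$, $\|\mathsf A^{\pm1}\|$ and $|e|$ are at most $R^{a_0}$.

\smallskip
\noindent{\bf Convention.} An exponent $C$ depends only on $n$, $r$ and $a_0$. Each statement holds when $N$ is large in terms of the exponents occurring in it, and $R$ is then large. No exponent depends on $N$.

\begin{pro}\label{random}
Almost surely the following hold, simultaneously for all the data above.

{\rm(i)} There is a disk $D_0\subset\T^d$ of radius $R^{-C}$ on which $U\le\max U-R^{-C}$.

{\rm(ii)} For each $b$ there is $b'$ such that $\{U\ge\max U-R^{-b'}\}$ is covered by $R^C$ disks of radius at most $1/8$, on each of which $U\ge\max U-R^{-b}$. We call them summit disks of order $b$.

{\rm(iii)} Let $d=2$ and $e\ge\max U$. For each $b$ there is $b'$ such that the following holds for every $a$. Let $D\subset D_0$ be a disk of radius at least $R^{-b}$. Let $g\in\Z^2$ be primitive and $\bar c\in\R^2$, both of norm at most $R^b$. On $\R^2/\Z g$ consider either the closed curves of class $g$, or the arcs joining two given points that do not lie over $D$. Take those that minimize $\cL_e-\int\bar c$ up to $R^{-b'}$ and have Euclidean length at most $R^a$ in all, and at most $R^b$ over $D$. Their projections cover an area at most $R^{-b}$ of the concentric disk $\frac12D$.
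\end{pro}

\begin{proof}
We use the same estimate three times. A bad configuration will involve $R^3$ coefficients of $\psi$, belonging to disjoint bumps. It will give functions $F_i$ as in (I), with slopes at least $R^{-b_1}$, that all lie within $R^{-b'}$ of one number. The {\it local data} are the bumps and $R^3$ grid points; there are $R^{O(b_1)R^3}$ choices of them. The {\it global data} are $P$ and finitely many numbers of polynomial size.

We round the global data to accuracy $R^{-a_1}$, rounding $P$ in the $C^{a_1}$ norm, with $a_1$ as large as needed. By \cite{KT}, the logarithm of the number of choices for $P$ is $O(R^{n(a_1+1)/(N-a_1)})$. So there are at most $\exp(2R)$ global choices. If $b'$ is large in terms of $b_1$, then (I) bounds the total probability by $\exp(-R)$. Almost surely there is no bad configuration for large $R$. In each use, the sign conditions that give the slopes hold with a margin larger than the effect of the chosen coefficients. Hence they hold for all values of those coefficients.

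Call $\theta$ {\it $b$-active} if $|\nabla P|\ge R^{-b}$ at some point of $\Xi(\pi^{-1}\theta,y)$. One partial derivative of $P$ then has a fixed sign near that point. Therefore, for $\ell\le R^{-b-C}$, some coefficient of $\psi$ changes $U$ monotonically and only within distance $\ell$ of $\theta$. The slope is at least $\ell^{C}$ within distance $\ell R^{-C}$ of $\theta$.

{\it First use.} For each $b$ there is $b'$ such that no $R^3$ points that are $b$-active and $R^{-b}$-separated all satisfy $U\ge\max U-R^{-b'}$. Here $F_i$ is the maximum of $U$ on a small disk that is centered at a grid point and contains the $i$-th point. By \eqref{P}, $|\nabla P|$ is somewhere bounded below by a constant. So there is a $1$-active disk of radius $R^{-C}$. The statement just proved gives a point in its central part with $U\le\max U-R^{-C}$. Since $U$ is $R^C$-Lipschitz, this proves (i), with $D_0$ active.

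{\it Second use.} Let $f$ be a partial derivative of $P$, and suppose $|\nabla f|\ge R^{-b}$ at $\Xi(x,y)$. Then $|f|\ge R^{-b'}$ at $\Xi(x',y)$ for some $x'$ in the same fiber of $\pi$. Indeed, the fiber contains a segment through $x$. Take $R^3$ points $x_i$ on it, at steps $R^{-b-6}$, and put $F_i=f(\Xi(x_i,y))$.

Descending on the order of the derivative, we find for each integer $b$ a number $b_2$ with the following property. If $\theta$ is not $b_2$-active, all derivatives of $P$ of orders $1$ to $b+2$ are at most $R^{-b-1}$ on $\Xi(\pi^{-1}\theta,y)$. By Taylor's formula, $|\nabla P|\le R^{-b}$ on the $R^{-1}$-neighborhood of that set. So $U$ varies by less than $R^{-b}/2$ on a disk of radius $R^{-C}$ about $\theta$.

The points of $\{U\ge\max U-R^{-b'}\}$ that are not $b_2$-active are covered by $R^C$ such disks. By the first use, for large $b'$ the remaining points are covered by $R^3$ disks of radius $R^{-b-C}$. This proves (ii).

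{\it Third use.} Suppose (iii) fails, and put $\ell=R^{-2b-C}$. The $3\ell$-neighborhood of one of the curves covers an area $O(\ell R^b)$ of $\frac12D$. So we can choose successively $R^3$ of the curves, $\gamma_i$, and points $p_i\in\gamma_i\cap\frac12D$, each at distance more than $3\ell$ from the preceding curves. Take the coefficient attached to $p_i$ and $\ell$, and round $p_i$ to a grid point.

Let $F_i$ be the infimum of $\cL_e-\int\bar c$ over curves of the given kind, of length at most $2R^a$, that pass within $\ell R^{-C}$ of $p_i$ and avoid the $2\ell$-disks about $p_j$ for $j>i$. Since $e-U\ge R^{-C}$ on $D_0$, these functions satisfy (I) with slope $\ell^C$. They all lie within $R^{-b'}$ of the minimum. This is a bad configuration.
\end{proof}

\section{Variational construction of connecting orbits}

Fix $E\in J$. Let $W$ be a subset of the energy level in $T\T^n$ that is invariant under the forward flow of $L$. It will be the set of states whose past has visited certain balls.

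\subsection{Attained states}
A {\it state} on a cover $M=\R^n/\mathbb L$ is a pair $\sigma=(c,\zeta)$ such that $L-\zeta-c$ has critical value $E$, while $L-\zeta-c_0$ has a smaller one for some $c_0$. A subgroup $\Gamma\subset\mathbb L$ is {\it admissible} if $c_0$ can be chosen equal to $c$ on $\Gamma$. The trivial group is always admissible. There is a smooth $u_0$, with $u_0-c_0\cdot x$ periodic, such that
\begin{equation}\label{strict}
L-\zeta+E-du_0\ge\kappa(1+|v|),\qquad\kappa>0 .
\end{equation}
We work on $\R^n$ with the action of $L-\zeta+E$. Its minimum $d(z,x)$ over curves from $z$ to $x$ is attained. Accordingly we add $c\cdot x$ to backward solutions, subtract it from forward ones, and put $\hat h(z,x)=\hi(z,x)+c\cdot(x-z)$.

We consider families of states lying in a finite-dimensional space. A family is {\it clean} if, for each of its states $\sigma$, the union of the lines of $\sigma$ has a neighborhood on which $d\zeta'=0$ for all states $\sigma'$ of the family near $\sigma$. The lines are then orbits of $L$. For a backward solution $u$, let $O(u)$ be the set of points at which no $u$-calibrated half-line meeting $\operatorname{supp}d\zeta$ ends. In a clean family this is an open set containing the $u$-lines.

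\begin{defi}
A function $f$ on an open set $O$ is {\it fed} if it is a subsolution in $O$ and, for each $x\in O$, there is $(x,v)\in W$ whose backward orbit under $L-\zeta$ is calibrated by $f$ until it leaves $O$ or has run for unit time. A function is {\it approximable} on $O$ if it is a uniform limit of fed functions. It is {\it $\Gamma$-approximable} if these can be taken fed on $O+\Gamma$, with $f-c\cdot x$ invariant under $\Gamma$. A state is {\it $\Gamma$-attained} if some backward solution $u$ is $\Gamma$-approximable on each relatively compact open subset of $O(u)$. For $\Gamma=0$ we say {\it attained}.
\end{defi}

The minimum of two fed functions is fed. Hence, for $\zeta=0$, being $\Gamma$-attained does not depend on the cover, and we apply the word to the class $c$. If $\zeta'-\zeta=d\chi$ on $O$ and $f$ is fed for $\zeta$, then $f-\chi$ is fed for $\zeta'$.

A state with finitely many static classes is {\it of type $h$} in either of two cases.

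(h1) Some connection joins two classes, at each of which only finitely many connections begin or end.

(h2) A deck involution $\iota$ of $M$ preserves the state, and the Aubry set is a disjoint union $G\cup\iota G$ of two sets of classes. Only finitely many connections join $G$ and $\iota G$, and $\min_{G\times\iota G}\hi>3\max_{G\times G}|\hi|$.

Let $\pi:\T^n\to\T^2$ be as in Section 2.3, and suppose $\Gamma=\Z^n\cap\ker\pi\subset\mathbb L$. A family is {\it of type $c$} if the following hold. The restriction $c|_\Gamma$ is constant and $\Gamma$ is admissible. The lines of each state miss some fiber of $\pi$. Each $\zeta$ is a combination of fixed forms $\pi^*\zeta_i$, where $\zeta_i$ is closed outside the lifts of a closed disk of $\T^2$ over which no line of the family passes. Such a family is clean.

\begin{theo}\label{chain}
{\rm(a)} If one state of a connected clean family of states of type $h$ is attained, then each of its states is $\Gamma$-attained for every admissible $\Gamma$.

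{\rm(b)} If one state of a connected family of type $c$ is $\Gamma$-attained, then all are.

{\rm(c)} Let $(c,0)$ be attained and of type $h$, and let $\mathcal B$ be an open set of the phase space that meets each of its lines. Then $c$ remains attained when $W$ is replaced by the forward orbit of $W\cap\mathcal B$.
\end{theo}

\subsection{Local steps}

\begin{lem}\label{aperture}
Let $K\subset O$ be closed, let $\sigma_j\to\sigma$, and let $f_j$ be fed on $O$ for $\sigma_j$. Let $v_j$ be a minimum of functions $d_j(\cdot,y)+\mathrm{const}$, realized by curves of duration at least $2$. Suppose $f_j\to u$ and $v_j\to v$ locally uniformly, and let $z_j\to z$ minimize $f_j+v_j$ on $K$. Suppose an orbit $\gamma$ through $z$ is calibrated near $z$ by $u$ and by $-v$, and reaches $\operatorname{int}K$ inside $O$ in forward or backward time less than $1$. Then any curves realizing $v_j(z_j)$ converge initially to $\gamma$, and for large $j$ they have a velocity in $W$ at some time in $[0,1]$.
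\end{lem}

\begin{proof}
Join such a curve to the backward orbit that feeds $f_j$ at $z_j$. Since calibrated curves have no corners, both halves converge to $\gamma$. On the part of the joined curve that stays in $O$, the function $f_j+v_j$ is at most its value at $z_j$. So the curve contains a minimum point $z'\in\operatorname{int}K$. If $z'$ precedes $z_j$, the joined curve realizes $v_j(z')$. It then has no corner at $z_j$, and its velocity there is in $W$. Otherwise replace $z_j$ by $z'$, which is preceded by interior points, and repeat the argument.
\end{proof}

\begin{lem}\label{propagate}
Let $\gamma$ be a $u$-line of a state of a clean family. If $u$ is approximable near $\gamma(t_0)$, it is approximable near $\gamma(t_1)$ for all $t_1\ge t_0+3$.
\end{lem}

\begin{proof}
Let $K$ be a small ball about $\gamma(t_0)$, let $f_j\to u$ be fed near $K$, and put $g_j=\min_{z\in K}[f_j(z)+d(z,\cdot)]$. Calibrated half-lines ending near $\gamma(t_1)$ follow $\gamma$ through $K$, so $g_j\to u$ there. The minimum of $u+d(\cdot,\gamma(t_1))$ on $K$ is attained only on $\gamma$. By Lemma \ref{aperture}, for $x$ near $\gamma(t_1)$ and large $j$, the curves realizing $g_j(x)$ enter $W$. They stay near $\gamma$, where $d\zeta=0$, so they remain in $W$.
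\end{proof}

\begin{lem}\label{long}
Let $\sigma$ belong to a clean family and let $\Omega\subset\R^n$ be open. Let $K_i$ be finitely many compact sets, with neighborhoods $O_i$ on which $\zeta'-\zeta=d\chi'$, where $\chi'\to0$ as $\sigma'\to\sigma$. Let $u_i$ be approximable on $O_i$. Assume:

$(*)$ If $\sigma_j\to\sigma$, $x_j\in\Omega$ and $\hat h_j(\cdot,x_j)+\mathrm{const}\to v$, then each minimum point $(i,z)$ of $u_i(z)+v(z)$, $z\in K_i$, lies on a line of $\sigma$ with the properties of $\gamma$ in Lemma \ref{aperture}.

\noindent Then, for $\sigma'$ close to $\sigma$ and fed functions $f_i$ close to $u_i$, the backward solution
$$
u'=\min_i\min_{z\in K_i}\big[f_i(z)-\chi'(z)+\hat h'(z,\cdot)\big]
$$
of $\sigma'$ is $\Gamma$-approximable on relatively compact open subsets of $\Omega\cap O(u')$, for each admissible $\Gamma$. The same holds if $K_i$ is only compact modulo $\Gamma$, provided $K_i$, $O_i$, $\chi'$ and $f_i-c\cdot x$ are $\Gamma$-invariant and $c'=c$ on $\Gamma$.
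\end{lem}

\begin{proof}
For a finite union $F\subset\mathbb L$ of cosets of $\Gamma$, put
$$
d_F(z,x)=\min_{m\in F}\,[d(z,x+m)-c\cdot m].
$$
The minimum is attained, by \eqref{strict}. Again by \eqref{strict}, $\hat h(z,x)$ is the lower limit of the bracket as $(c-c_0)\cdot m\to\infty$. The brackets are equi-Lipschitz. So there is a sequence of sets $F$ for which $d_F\to\hat h$ locally uniformly and the durations of the minimizers tend to infinity. Apply this to $\sigma'$, and replace $\hat h'$ by $d'_F$ in the definition of $u'$. We obtain functions $g_F\to u'$ with the required invariance.

Suppose the lemma fails. Then there are $\sigma_j\to\sigma$, $f_{i,j}\to u_i$, and curves $\gamma_j$ realizing $g_{F_j}(x_j)$ whose final velocities are not in $W$. For each $j$ we may take $F_j$ as far along its sequence as we wish. So we may assume three things. First, $d_{F_j}(\cdot,x_j)+\mathrm{const}$ converges to some $v$ as in $(*)$. Second, every arc of $\gamma_j$ of duration at most $j$ minimizes the action on $M$ up to $1/j$. Third, the last arc of duration $j$ avoids $\operatorname{supp}d\zeta_j$, because it is close to a curve calibrated by $u'_j$.

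By Lemma \ref{aperture}, $\gamma_j$ enters $W$ by time $1$ and starts close to a line of $\sigma$. By the second property, arcs far from both ends also converge to lines of $\sigma$. Since the family is clean, $\gamma_j$ avoids $\operatorname{supp}d\zeta_j$ altogether. So it is an orbit of $L$ and ends in $W$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{chain}}
For (a) and (b) we show: if $\sigma$ is a limit of attained, respectively $\Gamma$-attained, states $\sigma_j$, then all states near $\sigma$ are $\Gamma$-attained. Connectedness then finishes the proof.

The corresponding solutions $u_j$ have a limit $u$. A neighborhood of the $u$-lines lies in $O(u_j)$ for large $j$. So $u$ is approximable on each bounded part of it on which $\zeta_j-\zeta$ has a primitive tending to zero. In particular, $u$ is approximable near each point of a $u$-line. It remains to find data satisfying $(*)$ with $\Omega=\R^n$, that is, for every forward solution $v$.

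In case (a) it suffices to check $(*)$ for $v=\hat h(\cdot,b)$, where $b$ is a class. Indeed, a general $v$ is a finite minimum of such functions plus constants. A minimum point for $v$ is a minimum point for each term that is active there.

{\it Case} (h1). Let the connection go from $a'$ to $a$, and put $u_a=\hat h(a,\cdot)$. We first show that $u_a$ is approximable at all points near $a$. If no $u$-line enters $a$, then $u=u_a+\mathrm{const}$ near $a$, by (W4). Otherwise let $\gamma$ be a $u$-line entering $a$. The minimum set of $u+\hat h(\cdot,a)$ consists of $u$-lines ending at classes $\preceq a$. By (W4) and (h1), $\gamma$ is isolated in it. Let $K$ be a small ball on $\gamma$, close to $a$. For $z$ and $x$ near $a$ we have $\hat h(z,x)=\hat h(z,a)+u_a(x)$. So Lemma \ref{long}, for the family $\{\sigma\}$ and a neighborhood $\Omega$ of $a$, proves the assertion. It holds for $a'$ as well.

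Choose small balls $K_1,\dots,K_l$ near $a$, one on each connection leaving $a$, and put $u_i=u_a$. By (W4) we may assume that each ball meets no other $u_a$-line. Let $2\kappa>0$ be the minimum of $u_a+\hat h(\cdot,a)$ on these balls. Choose one more ball $K_*$ on the connection from $a'$, very close to $a$. On it use the function $u_{a'}-u_{a'}(a)+\kappa$, which is approximable by Lemma \ref{propagate}.

For $b=a$ the minimum in $(*)$ is $\kappa$. It is attained only in $K_*$, on the connection. For $b\ne a$ the ball $K_*$ gives nearly $\kappa+u_a(b)$. The other balls give $u_a(b)$, by (W4), and only on the connections. This proves $(*)$.

{\it Case} (h2). We regard solutions as functions on $M$. Replace $u$ by $\min(u,u\circ\iota)$, which is still approximable near the Aubry set. Put $\Delta=\max_{G\times G}|\hi|$ and $m=\min_{G\times\iota G}\hi$. The oscillation of $u$ on the Aubry set is at most $\Delta$. Hence $u_G=\min_{a\in G}[u(a)+\hi(a,\cdot)]$ equals $u$ near $G$.

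For $u_G$, no class of $\iota G$ precedes a class of $G$. So the finitely many $u_G$-lines from $G$ to $\iota G$ are isolated among the $u_G$-lines. Put a small ball on each of them, close to $\iota G$, with the function $u_G$; it is approximable there by Lemma \ref{propagate}. Add the images of these data under $\iota$. For $b\in\iota G$ the first balls give $u_G(b)\le\max_Gu+m+\Delta$, attained only on the lines. Their images give nearly $\min_Gu+2m$ or more, which is larger. By symmetry, $(*)$ holds.

{\it Type $c$.} The function $\vartheta=u-u_0$ is $\Gamma$-invariant and differs boundedly from a linear function of $\pi x$. By \eqref{strict} it increases at rate at least $\kappa$ along $u$-lines. Normalize these lines by $\vartheta(\gamma(0))=0$. They depend continuously on $\gamma(0)$. Each plane curve $\pi\gamma$ runs from one end of a double cone to the other, staying at bounded distance from the cone.

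Let $p$ be a point over which no line passes, and let $e_1,e_2$ be a basis of $\pi\mathbb L$. Let $\mathcal X$ be the set of $u$-lines whose projections have odd intersection number with $[p,p+e_1]$ or with $[p,p+e_2]$. This set is open and closed among the $u$-lines, and compact modulo $\Gamma$. Every $\pi\gamma$ separates two points of $p+\pi\mathbb L$, hence two adjacent ones. So every $u$-line has an $\mathbb L$-translate in $\mathcal X$.

Let $K$ be a thin closed neighborhood of $\{\gamma(0):\gamma\in\mathcal X\}$. A $u$-line that meets $K$ belongs to $\mathcal X$ and reaches $\operatorname{int}K$ in a short time. For a forward solution $v$, the minimum set of $u+v$ is an $\mathbb L$-invariant union of lines, so it meets $K$. This proves $(*)$.

It remains to see that each $\pi^*\zeta_i$ has a $\Gamma$-invariant primitive near $K$. On a large planar disk, outside the lifts of its own disk, $\zeta_i$ is an exact form plus a combination of the angle forms about their centers. Each angle has a continuous determination at the points $\pi\gamma(0)$, $\gamma\in\mathcal X$. To get it, follow these curves forward until they all lie in a half-plane not containing the center. The determination extends to a neighborhood. So $u$ is $\Gamma$-approximable near $K$, and Lemma \ref{long} proves (b).

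For (c), use the construction of (a) with $\sigma'=\sigma$. The long minimizers in Lemma \ref{long} contain arcs converging to lines. So they meet $\mathcal B$ after they have entered $W$. \qed

\smallskip
Two classes with $\alpha=E$ are called {\it linked} if, for every $W$, one is attained exactly when the other is.

\section{Channels and magnetic confinement}

In this section $H$ is regular and $k\in\Z^n$ is primitive. Let $M_q$ and $M_\infty$ be the quotients of $\R^n$ by $\{m\in\Z^n:k\cdot m\in q\Z\}$ and by $\{m\in\Z^n:k\cdot m=0\}$. We call $k\cdot x$ the {\it height}. The {\it chord} of a coset $c+\R k$ is its intersection with $\{\alpha\le E\}$. The coset is {\it tangent} if the minimum of $\alpha$ on it is $E$, and {\it wide} if its chord has positive length. The chords of the tangent cosets form the channel of the resonance $k$. Part (ii) of the next lemma follows Massart \cite{Ms}.

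\begin{lem}\label{flat}
{\rm(i)} Let $(c,\zeta)$ be a state on $M_q$, and fix a subsolution. Let $s_+$ and $s_-$ be the infima of the defects of curves that cross an embedded slab $\{t_1\le k\cdot x\le t_2\}$ inside it, upwards and downwards. Then the chord of $L-\zeta$ contains $c+s_+k/q$ and $c-s_-k/q$.

{\rm(ii)} Let $c$ be interior to the chord of a tangent coset. Then $(c,0)$ is of type $h$ on $M_2$. Near $c$, the function $\alpha$ is constant in the direction $k$. Each class near $c$ has closed curves in $M_\infty$ of duration at least $1$, uniformly bounded diameter and arbitrarily small action.
\end{lem}

\begin{proof}
(i) A closed curve whose height increases by $jq$, $j>0$, crosses the slab upwards $j$ times. So its action is at least $js_+$. The case $j<0$ is similar.

(ii) Take $C^1$ subsolutions $u_\pm$ for $c\pm sk$, and put $w=sk\cdot x+(u_+-u_-)/2$. By convexity, $(u_++u_-)/2+\chi(w)$ is a subsolution for $c$ whenever $\chi$ is $s$-periodic and $|\chi'|\le1$. So $w$ modulo $s$ is constant on each of the finitely many classes. By (W5), the Aubry sets of all classes near $c$ avoid a fixed band $w^{-1}(I+s\Z)$, where $I$ is a closed interval.

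The band supports a closed form of class $k$. Adding small multiples of it to a strict subsolution shows that $\alpha$ is locally constant along $k$. By strictness, closed curves of small action through an Aubry point avoid the band. So they lift to closed curves of bounded diameter in $M_\infty$. For the same reason there are at least two classes on $M_2$. Regularity and (W4) give (h1).
\end{proof}

In particular, a tangent coset close to a wide one is wide. The interior classes of a wide tangent chord are all linked, by Theorem \ref{chain}.

Let $k_1,k$ be a basis of a primitive lattice $\Lambda$, with real span $\Lambda_\R$. Put $\pi x=(k_1\cdot x,k\cdot x)$ and $\Gamma=\Z^n\cap\ker\pi$. A class $c$ with $\alpha(c)=E$ {\it has a gap} for $k$ if some fiber of $\pi$ is missed by all curves $\R\to M_\infty$ that are calibrated by a subsolution of $L-c+E$ on $M_\infty$. This depends only on the coset of $c$.

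\begin{pro}\label{magnetic}
Let $T$ be a compact connected set of classes whose cosets are tangent. Suppose that, whenever the coset of $t\in T$ is not wide, it has a gap, and the coset of $t'-\lambda k_1$ is wide for all $t'\in T$ near $t$ and all $\lambda$ in a fixed interval $(0,\lambda_0)$. Let $c_1$ be interior to the chord of some $t_1\in T$, and let $t_0\in T$.

{\rm(a)} If the coset of $t_0$ is wide, the interior classes of its chord are linked to $c_1$.

{\rm(b)} If $\alpha(c_0)<E$ for some $c_0\in t_0+\Lambda_\R$, then the chord of $t_0$ contains a class that is $\Gamma$-attained exactly when $c_1$ is attained.
\end{pro}

\begin{proof}
{\it The forms.} The set of $t\in T$ whose cosets are not wide is compact. Cover it by finitely many small open sets $T_i$, each with a closed rational disk $D_i\subset\T^2$ lying in the gaps of all $t\in\overline{T_i}$. Choose continuous functions $\beta_i\ge0$, supported in $T_i$, such that $\beta=\sum\beta_i$ is positive on that compact set. Let $\beta$ vanish at $t_1$, and also at $t_0$ in case (a).

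A two-form of integral one supported in a lift of $D_i$ to $\T\times\R$ has a primitive that vanishes below the disk and equals $\pm d\theta_1$ above it. Subtract its translate by an integer height $q_0$, and pull back by $\pi$. After a choice of sign we get a form $\zeta_i$, bounded independently of $q_0$, with three properties. It is closed outside $\pi^{-1}D_i$. It vanishes outside a slab of width $q_0+3$, the {\it zone}. It equals $k_1$ on a slab of width $q_0-3$. For large $q$ we regard $\zeta_t=\sum\beta_i(t)\zeta_i$ as a form on $M_q$. The complement of the zone is the {\it moat}.

Fix $c_0$ with $\alpha(c_0)<E$; in case (b) take the given one. For small $\beta$ there is a unique $\tau(t)>0$ such that the coset of
$$
c(t)=c_0+\tau(t)(t-c_0)-\beta(t)k_1
$$
is tangent for $L-\zeta_t$. This follows from convexity. The function $\tau$ is continuous and $\tau=1+O(\beta)$.

If the $\beta_i$ are small enough, independently of $q_0$ and $q$, then for $t\in\overline{T_i}$ no line on $M_{2q}$ of these states passes over $D_i$. Otherwise a limit of such lines and of their subsolutions, lifted to $M_\infty$, would contradict the gap. Fix such $\beta_i$. The states then form a clean family.

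{\it The moat.} As $q_0\to\infty$ we have $\tau\le1+o(1)$, uniformly. Indeed, the subsolutions on ever wider zones have a limit on $M_\infty$. Averaging its differential over the deck translations gives a periodic subsolution for a class in the limiting coset of $c_0+\tau(t-c_0)$.

For $\frac12\le\tau\le1$, the coset of $c_0+\tau(t-c_0)-\beta(t)k_1$ is wide, by the hypothesis and convexity. So for large $q_0$ the coset of $c(t)$ is close to a compact set of wide cosets. If it is close to one that meets $\{\alpha<E\}$, it is wide. If it is close to a tangent one, Lemma \ref{flat}(ii) applies. The closed curves given there fit into the moat when $q$ is large. So the locally constant value of $\alpha$ is at most $E$, and the coset is again wide.

Thus the chords of $L$ in these cosets have length at least $2\kappa>0$, uniformly. Consequently a curve in the moat whose height changes by $z$ and then comes back has action at least $2\kappa z-C$. On the other hand, points of equal height are joined with action at most $C$.

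Fix $q_0$ and let $q$ be much larger. By Lemma \ref{flat}(i), applied to the moat, the chords of $L-\zeta_t$ have length at least $\kappa$. Keep the states at distance at least $\kappa/3$ from the ends of these chords. They form a compact set that maps onto $T$ with connected fibers, so they form a connected family. For these states, closed curves of small action do not wind in height. By the preceding estimate, the heights on any static class differ by at most $q_0+C$.

{\it The states are of type $h$ on $M_{2q}$.} They have finitely many classes, by regularity. Suppose first that the coset of $c(t)$ meets $\{\alpha<E\}$. Then every class meets one of the two zones of $M_{2q}$. Let $G$ consist of the classes at one zone. Then $|\hi|\le Cq_0$ on $G\times G$. The subsolutions on $M_q$ for the two ends of the chord give $\hi\ge\kappa q/3-Cq_0$ on $G\times\iota G$. A connection between $G$ and $\iota G$ spans a greater height than any Aubry orbit, so it is free. This proves (h2).

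Suppose now that the coset of $c(t)$ is tangent for $L$, and let $b$ be interior to its chord. The static classes of $L-b$ lift to compact sets in $M_\infty$. Those lying deep in the moat are classes of our state. Take two of them in the middle of the moat. A chain of connections joining them as in (W4) stays at bounded distance from them. Let $a$ be any class on the chain, and consider the connections that begin or end at $a$.

Those that leave the middle half of the moat are free, as before. The others minimize the action of $L-b+E$ on $M_\infty$, because a competitor that leaves the moat can be shortened. Since $b$ is interior to its chord, they are connections of $L-b$ on a fixed large finite cover. By regularity both kinds are finite in number. This proves (h1).

Part (a) now follows from Theorem \ref{chain}(a). For (b), that theorem shows that a state over $t_0$ is $\Gamma$-attained exactly when $c_1$ is attained. If $\beta(t_0)=0$ we are done. Otherwise replace $\beta_i$ by $\lambda\beta_i$, $0\le\lambda\le1$, and take the whole chords over $t_0$. This is a connected family of type $c$ that contains the chord of $t_0$ for $L$. Apply Theorem \ref{chain}(b).
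\end{proof}

\section{Dynamics around resonances}

Let $H$ be regular, with $Q=\eps P$, where $P$ satisfies \eqref{P} and $0<\eps\le R^{-N}$. Assume the conclusions of Proposition \ref{random}. Note that $|\alpha-h|\le\eps$.

\subsection{Averaging}
Let $y\in B$, $\omega=\nabla h(y)$ and $\pi\omega=0$. Let $K$ be a fixed power of $R$, and assume
\begin{equation}\label{nonres}
|m\cdot\omega|\ge\sqrt\eps\,K^{n+2}\qquad\text{for } m\in\Z^n\setminus\Lambda,\ |m|\le K .
\end{equation}
Put $\mathsf A=\pi h''(y)\pi^T$, $e=(E-h(y))/\eps$ and $\nu=R^CK^{-1/(n+1)}$. Let
$$
\F=\{\bar c\in\R^d:\alpha(y+\sqrt\eps\,\pi^T\bar c)\le E\}.
$$
On $\R^n/(\Z^n\cap\ker\pi)$ we use the action $\mathcal S(\gamma)=\eps^{-1/2}\int(L-y+E)\,dt$. Each $\bar c\in\F$ gives a subsolution $f$ for $\mathcal S$ such that $f-\bar c\cdot\pi x$ is periodic. Write $\cL=\cL_{e+2\nu}$, and let $\bar d$ be its distance on $\R^d$.

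\begin{lem}\label{average}
Suppose $\F\ne\varnothing$, and let $f$ be a subsolution for $\mathcal S$.

{\rm(a)} If $U\le e-\nu$ on $\pi\gamma$, then $\mathcal S(\gamma)\ge\cL_{e-\nu}(\pi\gamma)-\nu$. If $U\le e-2\nu$ on $\pi\gamma$, then $\mathcal S(\gamma)$ tends to infinity with the duration.

{\rm(b)} We have $e\ge\max U-\nu$ and $f(x')-f(x)\le\bar d(\pi x,\pi x')+\nu$.

{\rm(c)} For each $b$, if $K$ is a large enough power of $R$, then $\mathcal S(\gamma)\ge\bar d(\pi x,\pi x')-R^{-b}$ for each curve $\gamma$ from $x$ to $x'$ with $\operatorname{diam}\pi\gamma\le R^b$.
\end{lem}

\begin{proof}
Approximate $P(\Xi(\cdot,y))$ within $O(R/K)$ by a trigonometric polynomial of degree $K$. By \eqref{nonres} its non-resonant part equals $\omega\cdot\nabla\chi$, where $\sqrt\eps\|\chi\|_{C^1}=O(1/K)$. For $|\beta|\le R^C$, Taylor's formula gives
$$
H(x,y+\sqrt\eps\,\pi^T\beta-\eps\nabla\chi)=h(y)+\eps\big[\tfrac12\langle \mathsf A\beta,\beta\rangle+U(\pi x)+O(R^C/K)\big].
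$$
Fenchel's inequality, with the best $\beta$ or with $\beta=0$, gives (a).

Use the slow time $s=\sqrt\eps\,t$, and consider curves $\omega t+z(s)$ with $|z'|\le R^C$. Up to a boundary term $O(1/K)$, their action is
\begin{equation}\label{slow}
\int\big[\tfrac12\langle h''(y)^{-1}z',z'\rangle+e-U(\pi z)+O(R^C/K)\big]\,ds .
\end{equation}
Put $\rho=C_1K^{-1/(n+1)}$ with $C_1$ large. The linear flow is $\rho$-dense in a fiber of $\pi$ after slow time $\rho$. To see this, take a Lipschitz bump of radius $\rho$, whose mean on the fiber is at least a constant times $\rho^n$. Approximate it within $O(1/(\rho K))$ by a polynomial of degree $K$, and use \eqref{nonres}. So any two points of a fiber are joined in slow time at most $2\rho$, with $|z'|\le1$ and action at most $R^C\rho$.

Now let $z$ be constant, with $U(\pi z)=\max U$. By what we just proved, $f$ is bounded on that fiber, so the action is bounded below. Hence $e\ge\max U-\nu$. Next lift a geodesic of $\cL$, parametrized at energy $e+2\nu$, so as to minimize the kinetic term in \eqref{slow}, and correct its end within the fiber. This proves (b).

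For (c), take summit disks of an order $b_1$ much larger than $b$. Let $b_1'$ be the corresponding exponent, and take $\nu$ much smaller than $R^{-b_1'}$. If $e>\max U+R^{-b_1'}$, discard the disks. Otherwise each has $\bar d$-diameter at most $R^{C-b_1/2}$. Outside the disks, $\cL_{e-\nu}\ge(1-O(\nu R^{b_1'}))\cL$.

Follow $\pi\gamma$ until it meets a lifted disk, skip to its last visit to that disk, and continue. There are at most $R^{C+2b}$ skips. By (b), applied with the two ends interchanged, each skipped arc has action at least $-R^{C-b_1/2}-\nu$. Apply (a) to the other arcs and add.
\end{proof}

\begin{pro}\label{single}
Let $\Lambda=\Z k$ with $k$ fixed. There is a power $K_1=R^C$ such that, if \eqref{nonres} holds with $K=K_1$ and the coset $y+\R k$ is tangent, then it is wide.
\end{pro}

\begin{proof}
Since $y$ minimizes $h$ on the coset, $|e|\le1$. Consider an upward and a downward crossing of the slab $\pi^{-1}D_0$. By Lemma \ref{average}(a) and Proposition \ref{random}(i), their actions add up to at least $R^{-C}-2\nu$. By Lemma \ref{average}(b), the increments of $f$ along them add up to at most $2\nu$. For small $\nu$, Lemma \ref{flat}(i) applies, and gives a uniform lower bound for the length of the chord.
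\end{proof}

\subsection{The gap}
From now on $d=2$, and \eqref{nonres} is assumed with $K$ as large a power of $R$ as we need. For primitive $g\in\Z^2$, let $k\in\Lambda$ be a primitive vector orthogonal to $g$. Then $\pi$ maps $M_\infty$ onto the cylinder $\R^2/\Z g$.

\begin{pro}\label{gap}
For each $b$ there is $b'$ with the following property. Let $\bar c\in\F$ and $\alpha(y+\sqrt\eps\,\pi^T\bar c)=E$. Suppose a closed curve $\varsigma$ of class $g$ satisfies $\cL(\varsigma)\le\bar c\cdot g+R^{-b'}$, and one period of its lift has diameter at most $R^b$. Then $y+\sqrt\eps\,\pi^T\bar c$ has a gap for $k$.
\end{pro}

\begin{proof}
Let $f$ come from a subsolution on $M_\infty$. Put $F(\theta)=\inf_x[f(x)+\bar d(\pi x,\theta)]$. This function is $1$-Lipschitz for $\bar d$, and $|F\circ\pi-f|\le\nu$ by Lemma \ref{average}(b). The {\it excess} of a curve in the cylinder is its length $\cL$ minus the increment of $F$ along a lift. It is non-negative and additive. For closed curves it equals $\cL-\int\bar c$ and does not depend on $f$.

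{\it Step 1.} By Proposition \ref{random}(iii) there are a point $p_0\in\frac12D_0$ and a number $\rho=R^{-b_1}$, with $b_1$ depending on $b$, such that no closed curve of class $g$ through $p_0$ is shortest up to $\rho$. Let $D\subset D_0$ be a disk about $p_0$, of radius $\rho R^{-C}$ and $\bar d$-diameter at most $\rho/100$.

We claim that a closed curve of excess at most $\rho/10$ that passes over $D$ is contractible, and hence has length at most $\rho/10$. Approximate it by a polygon in general position and cut this into simple loops. The contractible loops have total length at most $\rho/9$. If there is an essential loop, then one of them passes within $\rho/9$ of $D$. It has class $\pm g$ and is shortest up to $\rho/9$. A detour through $p_0$ gives a contradiction.

{\it Step 2.} Let $\rho_1\ll\rho$ be a negative power of $R$, to be chosen in Step 3, and let $R^{-b'}\le\rho_1$. A {\it ring} is an essential closed curve of excess at most $\rho_1$ and length at most $R^{2b+C}/\rho_1$. Rings do not pass over $D$. Fix a lift of $D$ to the cylinder, and translates $\varsigma^\pm$ of $\varsigma$ above and below it, at distance $O(R^b)$.

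Among the rings that separate $D$ from the lower end, choose by compactness one, $\tau^-$, that reaches the greatest height. Any other such ring meets $\tau^-$ or is separated from $D$ by $\tau^-$. Choose $\tau^+$ symmetrically. Then any path from $D$ to a ring, continued by at most one turn along the ring, meets $\tau^-\cup\tau^+$.

Choose a {\it base point} on each of $\varsigma^\pm$ and $\tau^\pm$. If $e\le\max U+2\nu$, take also summit disks of $\bar d$-diameter less than $\rho_1$, disjoint from $D_0$. Add as base points the centers of their lifts that meet the annulus between $\varsigma^-$ and $\varsigma^+$. There are at most $R^{2b+C}$ base points, whatever $\rho_1$ is, and they do not depend on $f$.

Suppose a curve $\R\to M_\infty$ calibrated by $f$ passes over $p\in D$. Follow its projection forward. If it meets neither $\varsigma^\pm$ nor a summit disk, then by Lemma \ref{average}(a) it travels arbitrarily far around the annulus. After a distance $R^{2b+C}/\rho_1$ it has returned within $\rho_1R^{-C}$ of an earlier position, after a non-zero number of turns. By Lemma \ref{average}(c), that position lies on a ring.

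In each of the three cases, Lemma \ref{average}(c) shows that the geodesic from $p$ to the point reached has excess at most $\rho_1$. Continue it along rings, or within the summit disk, to a base point. If $\varsigma^\pm$ is met on the way, continue along $\varsigma^\pm$ instead. Do the same backwards. We obtain an arc through $p$ that joins two base points and has excess at most $20\rho_1$.

{\it Step 3.} This arc minimizes $\cL-\int\bar c$ up to $20\rho_1$. It meets only those lifts of $D$ that lie in the annulus. Close up its part between the first and the last visit to one of them. By Step 1, that part has length at most $\rho/10$. So the Euclidean length of the arc over $D$ is at most $R^{2b+C}$. Its total Euclidean length is polynomial in $R$, because $e+2\nu-U\ge\nu$.

Choose $\rho_1$ by Proposition \ref{random}(iii), so that the arcs for all pairs of base points together cover less than the area of $\frac12D$. An uncovered point of $\frac12D$ gives the gap.
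\end{proof}

\subsection{Crossing a double resonance}
Let $\omega_0\neq0$ satisfy $\pi\omega_0=0$. Suppose that $|m\cdot\omega_0|\ge R^{-C}|m|^{-C}|\omega_0|$ for $m\notin\Lambda$. Define $y_e$ by $\nabla h(y_e)\in\R_+\omega_0$ and $h(y_e)=E-\eps e$. Then \eqref{nonres} holds at $y_e$. Write $\F_e$ for the corresponding set $\F$. Fix $e_1$ with $R\le e_1\le R^{a_0}$. The {\it exit} $g$ is the coset parallel to $k$ that touches $\F_{e_1}$ where $\bar c\cdot g$ is largest. It is tangent.

\begin{pro}\label{double}
If two exits $g,g'$ with $|g|,|g'|\le R^{a_0}$ are wide, then the interior classes of their chords are linked.
\end{pro}

\begin{proof}
Let $\mathrm{sys}(e)$ be the least $\cL$-length of a non-contractible curve in $\T^2$.

{\it Small systole.} We claim that there is a negative power $\rho$ of $R$ such that, if $\mathrm{sys}(e)\le\rho$, then the lines of each class of $\partial\F_e$ miss a fiber of $\pi$. Take summit disks of a high order $b_1$. If $\rho$ is small, a non-contractible curve of length $\rho$ lies in their union, and $e\le\max U+R^{-b_1}$; here we use that $U$ is $R^C$-Lipschitz. Joining the centers of intersecting disks, we find a simple non-contractible polygon $\varsigma$. Its Euclidean length is at most $R^C$, and $\cL(\varsigma)\le R^{C-b_1/2}$. Its class $g_0$ is primitive, and $|\bar c\cdot g_0|\le\cL(\varsigma)$ for $\bar c\in\F_e$. For large $b_1$, Proposition \ref{gap} applies to $g_0$ and proves the claim. Fix this $\rho$.

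{\it Large systole.} Suppose $\mathrm{sys}(e)\ge\rho$ and $\F_e\ne\varnothing$. Put $l=R^C\rho^{-2}$. Points at Euclidean distance $l$ have $\bar d$-distance at least $\rho/2$. Indeed, a path between them contains two points that nearly differ by a non-zero integer vector. Cut any curve at the successive times at which its projection has moved by $l$. By Lemma \ref{average}(c), for any prescribed $b$, its action is at least $(1-R^{-b})$ times the $\bar d$-distance of its ends, up to a bounded term.

Hence $\F_e$ contains $(1-R^{-b})$ times the dual unit ball of the stable norm of $\cL$. In particular $0\in\operatorname{int}\F_e$. Put $\lambda(e)=\max_{\F_e}\bar c\cdot g>0$. By Hedlund's theorem \cite{Ba}, the length of a shortest closed geodesic of class $g$ equals the stable norm of $g$. This length is therefore at most $\lambda(e)+R^{C-b}$. The diameter of one period is at most $R^Cl/\rho$, a bound independent of $b$. By Proposition \ref{gap}, the coset $\{\bar c\cdot g=\lambda(e)\}$ has a gap. The same holds for $g'$.

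{\it The path.} Decrease $e$ from $e_1$ to the first value $e_0$ at which either $\mathrm{sys}(e_0)=\rho$, or the minimum of $\alpha$ on $y_{e_0}+\Lambda_\R$ equals $E$. Complete $k$ to a basis $k_1,k$ of $\Lambda$, with $k_1$ equal to $1$ on $g$. Let $T$ be the closure of
$$
\{y_e+\sqrt\eps\,\lambda(e)k_1:e_0<e\le e_1\}.
$$
If the minimum at $e_0$ equals $E$, add the segment $y_{e_0}+\sqrt\eps\,[0,\lambda(e_0)]k_1$. Then $T$ is compact and connected, and its cosets are tangent. Cosets with $0\le\bar c\cdot g<\lambda(e)$ are wide, since $0\in\operatorname{int}\F_e$. So Proposition \ref{magnetic} applies, both for $g$ and for $g'$.

If the minimum at $e_0$ equals $E$, part (a) links both exits to the class $y_{e_0}$. Otherwise $\mathrm{sys}(e_0)=\rho$, and the closed curve $\partial\F_{e_0}$ is a family of type $c$. Then part (b) and Theorem \ref{chain}(b) link the two exits.
\end{proof}

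\section{Proof of the main theorem}

\subsection{The resonant path}
Fix $\delta>0$. Choose pairwise independent primitive vectors $k^1,\dots,k^l$ of large norm, and vectors $\omega_i\perp k^i$ whose directions form a fine net of the sphere. Since $n\ge3$, we can also choose non-zero vectors $\omega_i'$ orthogonal to $k^i$ and $k^{i+1}$. The segments $[\omega_{i-1}',\omega_i]$ and $[\omega_i,\omega_i']$ lie in $(k^i)^\perp$ and form a path.

For almost every choice there are $\kappa>0$ and $\tau=\tau(n)$ with the following properties. If $m\notin\Z k^i$, then $|m\cdot\omega_i|\ge\kappa|m|^{-\tau}$. If moreover $m\cdot\omega=0$ at a point $\omega$ of one of the two segments, then
\begin{equation}\label{dioph}
|m'\cdot\omega|\ge\kappa(|m||m'|)^{-\tau}\qquad\text{for all integer } m'\notin\operatorname{span}(k^i,m).
\end{equation}
Indeed, let $\omega'$ be the other end of the segment. The expression
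$$
(m\cdot\omega')(m'\cdot\omega_i)-(m'\cdot\omega')(m\cdot\omega_i)
$$
is a non-zero bilinear form in $(\omega',\omega_i)$, with integer coefficients in lattice bases. By the Borel--Cantelli lemma it almost surely has a polynomial lower bound. It is also $O(|m||m'\cdot\omega|)$. The first property is proved in the same way.

\subsection{The transition chain}
Let $H$ be as in Section 5, and let $K_1$ be given by Proposition \ref{single}. Consider a segment of the path lying in $k^\perp$. For each unit vector $\omega\perp k$ there is a unique $y$ with $\nabla h(y)\in\R_+\omega$ whose coset is tangent, and it depends continuously on $\omega$. The reason is that the subdifferential of $\alpha$ is close to $\nabla h$. So the minimum of $\alpha$ on the coset increases strictly with $|\nabla h(y)|$ near the level $E$.

Mark the points of the segment at which $m\cdot\omega=0$ for some $m\notin\Z k$ with $|m|\le K_1$. The junctions $\omega_i'$ are marked, and the points $\omega_i$ are not. Each interval between marked points determines the signs of the numbers $m\cdot\omega$. Consider the directions in $k^\perp$ that have these signs and satisfy $|m\cdot\omega|\ge C_2\sqrt\eps K_1^{n+2}|\omega|$, for a large constant $C_2$. They form a convex cone. By Proposition \ref{single}, their chords have lengths bounded below. The interiors of these chords therefore form a connected set. By Lemma \ref{flat}(ii) and Theorem \ref{chain}(a), all classes in this set are linked.

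At a marked point $\omega_0$, let $\Lambda$ be the primitive lattice spanned by $k$ and $m$. It has a basis $k_1,k$ with $|k_1|=O(K_1)$. Put $e_1=K_1^{2n+5}$. By \eqref{dioph}, Section 5.3 applies, with $a_0$ depending only on $n$ and $r$.

We check that each exit belongs to the cone of an adjacent interval. Choose the sign of $k_1$ so that $k_1\cdot\omega>0$ on that interval, and let $g=(1,0)$. Let $y'$ minimize $h$ on the exit $g$. Then $y'-y_{e_1}=ak_1+a'k$ with $0<a=O(\sqrt{\eps e_1})$. By convexity,
$$
a\,k_1\cdot\nabla h(y')\ge h(y')-h(y_{e_1})\ge\eps(e_1-1).
$$
So $k_1\cdot\nabla h(y')$ is at least a constant times $\sqrt{\eps e_1}$. This gives the required inequalities for $m\in\Lambda$. For $m\notin\Lambda$ they follow from \eqref{dioph}.

Thus the exits are wide. Proposition \ref{double} links the cones on the two sides of each marked point, including the junctions. Consequently there are mutually linked classes $c_1,\dots,c_l$ of type $h$, where $c_i$ lies in the chord of direction $\omega_i$.

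\subsection{Conclusion}
Let $y_i\in h^{-1}(E)$ have frequency direction $\omega_i$. As $R\to\infty$, we have $c_i\to y_i$, and the lines of $c_i$ converge to linear orbits on $\T^n\times\{y_i\}$. Each such orbit is dense in a torus $k^i\cdot x=\mathrm{const}$. So the $k^i$ and $\omega_i$ can be chosen, uniformly for $E$ near $J$, with the following effect. There are finitely many open sets of diameter less than $\delta/2$, one near each point of a $\delta/4$-net of the level, each of which meets all lines of some $c_i$.

Start with $W$ equal to the whole level. Then $c_1$ is attained, because a backward solution is itself fed. Use the links and Theorem \ref{chain}(c) alternately, once for each of these open sets. At the end some class is still attained, so the final set $W$ is non-empty. The orbit of any of its points has visited all the open sets. So $H$ is $\delta$-diffusive. Only finitely many exponents were used, each depending only on $n$ and $r$. This fixes $N=N(n,r)$.

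Now put $s_0=2N^2$. Let $Q$ be non-constant with $\|Q\|_{C^{s_0}}<\eps_0$. Put $\eps=\max Q-\min Q$, $P=(Q-\max Q)/\eps$ and $R=\lfloor\eps^{-1/N}\rfloor$. By interpolation,
$$
\|P\|_{C^N}=O(\eps^{-N/s_0})\le R .
$$
The number $R$ is large when $\eps_0$ is small. The constant $\max Q$ only shifts the energy slightly. Hence, for $\eps_0$ depending on $\Psi$ and $\delta$, every non-constant $Q$ in the ball for which \eqref{H} is regular gives a $\delta$-diffusive Hamiltonian. Since $\Psi$ is Lipschitz on bounded sets, the same holds for $H_0+Q$ after a change of $\delta$.

For each finite $s\ge s_0$, apply Theorem \ref{finite} to a countable dense set of small Morse functions $Q_0\in C^s$ and to a sequence $\varrho\to0$. By Fubini's theorem, for almost every $\Psi$ the regular potentials are dense in the ball, for all these $s$. Almost every $\Psi$ also satisfies Proposition \ref{random}. So the $\delta$-diffusive potentials are dense.

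They also form a $C^2$-open set. Indeed, on each level a finite orbit segment suffices, this segment persists on nearby levels of nearby systems, and $J$ is compact. Smoothing then gives the case $s=\infty$. This proves Theorem \ref{main}. \qed

\end{document}
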